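\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{proposition}{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\ii}{\mathrm i}
\newcommand{\x}{\pmb x}
\newcommand{\z}{\pmb z}
\newcommand{\bb}{\pmb b}
\newcommand{\cc}{\pmb c}
\newcommand{\pth}{\mathsf p}
\newcommand{\dist}{\mathbf{dist}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Phase Retrieval from One Diffraction Pattern:\\ Near-Linear Photon Count and Running Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
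\maketitle

\begin{abstract}
We study classical phase retrieval, in which an image with $n=N^d$ pixels must be recovered from one oversampled diffraction pattern, with no known mask or reference wave. The pixels are independent complex Gaussians whose variances are unknown and arbitrary within a bounded range, as in the usual model of a rough object. For the Poisson model, we reach any fixed relative accuracy with $O(n)$ photons and $O(n\log n)$ operations when $d\ge3$, and with $n\log^{O(1)}n$ photons and operations when $d=2$. Every estimator needs order $n$ photons. For the heavy-tailed model, the same method tolerates an inverse polylogarithmic noise level with no moment assumption. No deterministic stability estimate can give these results, because adversarial noise of relative size $N^{-1/2}$ already prevents recovery.

The proof has two parts. A residue argument shows that the complex zero set of the Fourier transform is irreducible locally, so that small patches of the detector can be phased separately. A multiscale synchronization then joins the patches and averages out their errors.
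\end{abstract}

\section{Introduction}

Let $\x=(x_k)_{k\in\Omega}$ be a complex image on a box of $n=N^d$ pixels. A far-field detector measures the quadratic quantities
\begin{equation}\label{eq:f}
|f(s)|^2,\qquad f(s)=\frac1{\sqrt n}\sum_{k\in\Omega}x_ke^{2\pi\ii k\cdot s/N},
\end{equation}
at the points $s$ of a grid. Recovering $\x$ from them is the original phase retrieval problem of optics and X-ray imaging \cite{Fienup}. A photon-counting detector gives the Poisson model
\begin{equation}\label{eq:poisson}
y_s\overset{\text{ind.}}\sim\mathrm{Poisson}\big(\lambda|f(s)|^2\big),
\end{equation}
where the dose $\lambda$ is proportional to the number of photons per pixel. Other detector errors are described by the heavy-tailed model
\begin{equation}\label{eq:heavy}
y_s=|f(s)|^2+\xi_s .
\end{equation}
Huang, Li and Needell \cite{HLN} analyzed both noise models for independent sub-Gaussian sampling vectors. In that setting $O(n)$ photons give a small relative error. They asked for a theory that covers realistic measurements. For \eqref{eq:f}, the most basic such measurement, the question is the following.
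\begin{itemize}
\item[]\textbf{\textit{Can an image be recovered from one diffraction pattern with a number of photons, and of operations, nearly proportional to its number of pixels?}}
\end{itemize}

\subsection{Prior Art and Bottlenecks}

\subsubsection{Coded Measurements}
Guarantees for Fourier measurements usually require several exposures through known random masks \cite{CLS}. The best results for PhaseLift use $O(\log n)$ masks, both for exact recovery \cite{HL} and for stable recovery \cite{CJWX}. For one known mask, uniqueness under constraints on the image and local convergence of a Douglas--Rachford iteration are treated in \cite{CF}.

\subsubsection{One Unmasked Pattern}
For $d=1$ there are typically exponentially many solutions. For $d\ge2$ almost every image is determined by exact data, since its Fourier transform is an irreducible polynomial \cite{BS,Hayes}. This led to algorithms that factor the intensity \cite{IL} or separate its complex zero sheets \cite{LFB}. They are sensitive to noise, and the iterative methods used in practice have no global guarantee; see \cite{BBE}. Barnett, Epstein, Greengard and Magland \cite{BEGM} exhibited several mechanisms of severe ill-conditioning. On the other hand, Elser and Eisebitt \cite{EE} proposed, on information-theoretic grounds, a uniqueness threshold in the number of photons per pixel.

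We know of no earlier proof that $n\log^{O(1)}n$ photons suffice, even with unlimited computation. One obstacle is that irreducibility is a global property of a polynomial with $n$ coefficients, and it is destroyed by very little noise. Another is that a slowly varying phase error is almost invisible in the data (Theorem~\ref{thm:adv}), so a bound on the size of the noise cannot be enough.

\subsection{Contributions of This Paper}
\begin{enumerate}
\item For Gaussian images with an arbitrary bounded variance profile, we recover $\x$ from one Poisson pattern in near-linear time. The photon count has the optimal order $n$ for $d\ge3$, and is optimal up to logarithms for $d=2$.
\item We obtain near-linear time recovery under independent heavy-tailed noise of inverse polylogarithmic level. We also show that adversarial noise of level $N^{-1/2}$ cannot be tolerated.
\item We prove a local irreducibility theorem for band-limited functions (Theorem~\ref{thm:irr}). Its constants depend on the size of the patch and not on $N$.
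\end{enumerate}
The separation of zero sheets is an idea of \cite{LFB}. Our residue argument is a local version of the classical proof of the Cayley--Bacharach theorem \cite[Chapter 5]{GH}. Least squares integration of phase differences is standard in wavefront sensing \cite{Fried}. Multiscale synchronization on grids, and the difference between $d=2$ and $d\ge3$, appear for independent edge noise in \cite{AMMSS}.

\subsection{Notation and Outline}
Constants $c,C$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $d$. For a finite set $Q$ we put $\|u\|_Q=(\avg_Q|u|^2)^{1/2}$. The orthogonal group $\mathrm O(2)$ acts on $\C=\R^2$. We write $\rho(\theta)$ for the rotation by $\theta$ and $|g|$ for the Frobenius norm.

An \emph{edge function} $\eta$ is an antisymmetric function on oriented nearest-neighbor edges of $\Z^d$. Its sum along a path $\pth$ is $\eta(\pth)$, and its \emph{curl} is the family of its sums around unit squares. In a box, the curl determines the sum along every closed path. The path from $v$ to $w$ that adjusts the coordinates in the order $1,\dots,d$ is $\pth(v,w)$.

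Sections~\ref{sec:setup} and~\ref{sec:main} give the model and the results, and Section~\ref{sec:arch} reduces the upper bounds to three propositions. Sections~\ref{sec:dec} and~\ref{sec:irr} develop the two main tools. Sections~\ref{sec:local} and~\ref{sec:proofs} finish the upper bounds, and Section~\ref{sec:lower} proves the lower bounds.

\section{Problem Setup}\label{sec:setup}

Fix $d\ge2$, let $N$ be a power of two, and let $\Omega=\Z^d\cap[-N/2,N/2)^d$. The function $f$ is $N$-periodic. The detector is $\mathcal G=(\frac13\Z/N\Z)^d$, which has $m=3^dn$ points, and data are extended periodically. Intensities do not see a global phase, a translation or a conjugate reflection. Extending images by zero, we therefore set
\[
\dist(\z,\x)=\min\big\{\|\z-e^{\ii\varphi}\x^\sharp(\cdot-l)\|_2:\ \varphi\in\R,\ l\in\Z^d,\ \x^\sharp\in\{\x,\overline{\x(-\cdot)}\}\big\}.
\]

\begin{assumption}[Image]\label{as:image}
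The pixels are independent, and $x_k\sim\mathcal{CN}(0,a_k^2)$ with $1/\kappa\le a_k\le1$. The profile $(a_k)$ is unknown to the estimator.
\end{assumption}

\begin{assumption}[Noise]\label{as:noise}
Either (a) the data follow \eqref{eq:poisson} with known $\lambda$, or (b) they follow \eqref{eq:heavy}, where the $\xi_s$ are i.i.d., independent of $\x$, and $\PP(|\xi_s|>\varepsilon)\le\varepsilon$.
\end{assumption}

Assumption~\ref{as:image} describes fully developed speckle from an object of reflectivity $a_k^2$ \cite{Goodman}. It also describes the wave that leaves a fixed object with moduli $a_k$ under one unknown Gaussian illumination. No smoothness of the profile is required. Running times count arithmetic operations, evaluations of elementary functions and random draws.

\section{Main Results}\label{sec:main}

Put $G=\log N$ if $d=2$, and $G=1$ if $d\ge3$.

\subsection{Poisson Model}

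\begin{theorem}\label{thm:poisson}
Suppose that Assumptions~\ref{as:image} and~\ref{as:noise}(a) hold. Let $0<\beta\le1/2$ and $\Lambda=\kappa G/\beta$. There is $C=C(d)$ such that, if $\lambda\ge\Lambda^C$ and $N\ge\Lambda^C$, an estimator $\z_\star$ computable in time $O(n\Lambda^C+n\log n)$ satisfies
\[
\dist(\z_\star,\x)\le\beta\|\x\|_2
\]
with probability at least $1-\beta$.
\end{theorem}

The expected number of photons is at most $3^d\lambda n$. For fixed $\kappa$ and $\beta$ we thus need $O(n)$ photons if $d\ge3$, and $n\log^{O(1)}n$ photons if $d=2$. The order $n$ cannot be improved.

\begin{theorem}\label{thm:lower}
Let $a_k\equiv1$, $\lambda\le n$ and $N\ge C$. Under \eqref{eq:poisson}, every estimator $\z$ with values in $\C^\Omega$ satisfies $\E\,\dist^2(\z,\x)\ge cn/(1+\lambda)$.
\end{theorem}

\subsection{Heavy-tailed Model}

\begin{theorem}\label{thm:heavy}
Suppose that Assumptions~\ref{as:image} and~\ref{as:noise}(b) hold. Let $0<\beta\le1/2$ and $\Lambda=\kappa\log N/\beta$. If $\varepsilon\le\Lambda^{-C}$ and $N\ge\Lambda^C$, the conclusion of Theorem~\ref{thm:poisson} holds.
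\end{theorem}

The noise may be biased and may have no finite moment. Its randomness, however, is essential.

\begin{theorem}\label{thm:adv}
Let $a_k\equiv1$ and $N\ge C$. There is a unitary map $U$ such that $\x'=U\x$, which has the same law as $\x$, and its transform $f_{\x'}$ satisfy
\[
\E\big\||f_{\x'}|-|f|\big\|_{\mathcal G}^2\le C/N,\qquad \PP\big(\dist(\x',\x)\ge\tfrac12\|\x\|_2\big)\ge1-e^{-cn}.
\]
\end{theorem}

Poisson noise changes the amplitudes by about $\lambda^{-1/2}$. An argument that uses only the size of the noise would therefore need order $N$ photons per pixel.

\section{Towards An Architecture}\label{sec:arch}

\subsection{A Common Form of the Two Models}

Let $A=A(d)\ge2$ be a large constant, fixed in Section~\ref{sec:local}. The patch size $L$ is a power of two with $L\ge C\kappa^{100}$ and $N\ge L^{2A}$. We work in the following \emph{reduced model}. Let
\[
X_s=f(s)+\sigma\Xi_s,\qquad 0<\sigma\le L^{-2},
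\]
where the $\Xi_s$ are i.i.d.\ $\mathcal{CN}(0,1)$ and independent of $\x$. Given $(\x,X)$, the $y_s$ are independent, each is drawn from one fixed Markov kernel applied to $X_s$, and
\begin{equation}\label{eq:noise}
\PP\big(\big|y_s-|f(s)|^2\big|>L^{-A}\big)\le L^{-A}.
\end{equation}
The field $(X_s,y_s)$ is stationary.

In the Poisson model, thin the counts to the dose $\lambda_0=L^{4A}$, and replace each count $j$ by an independent $\mathrm{Gamma}(j+1,1)$ variable divided by $\lambda_0$. By the Poisson mixture representation of the noncentral chi-square law, the result has exactly the law of $|X_s|^2$ given $\x$, with $\sigma=\lambda_0^{-1/2}$. Chebyshev's inequality gives \eqref{eq:noise}.

In the heavy-tailed model, add independent $\mathcal N(0,N^{-2})$ noise to the data and take $\sigma=N^{-d-3}$. Replacing $|f(s)|^2$ by $|X_s|^2$ then changes the joint law of $(\x,y)$ by $O(mN\sigma)=O(N^{-2})$ in total variation. Condition \eqref{eq:noise} holds if $\varepsilon\le L^{-A}/3$.

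The cost of dependence between patches will be
\[
K=C\kappa^2\log^{2d}(1/\sigma).
\]
In the Poisson model it does not involve $N$.

\subsection{Local Decoding and Synchronization}

The first step phases one patch, up to an element of $\mathrm O(2)$ and a small linear phase.

\begin{proposition}[Local decoding]\label{prop:local}
There are a constant $C_*\ge6$ and a deterministic $\bb_0\in\R^d$ with $|\bb_0|\lesssim\log L/L$ for which the following holds. Let $Q=\Z^d\cap[0,2L)^d$ and $u(w)=e^{\ii\bb_0\cdot w}X_w/|X_w|$. From the $y_s$ with $|s|_\infty\le(C_*-1)L$ one can compute, in time $L^C$, a unimodular function $\hat u$ on $Q$ such that
\[
\E\min_{g\in\mathrm O(2)}\|g\hat u-u\|_Q\le L^{-1/5}.
\]
\end{proposition}

It remains to align the patches. Let $\mathsf S_v$ be the shift $(X_s,y_s)\mapsto(X_{s+v},y_{s+v})$.

\begin{definition}
A \emph{scheme} of scale $\ell$, a power of two, consists of \emph{frames} $g_i\in\mathrm O(2)$ for $i\in\Z^d$ and \emph{links} $h_{ij}=h_{ji}^{-1}\in\mathrm O(2)$ for neighbors $i,j$, with two properties.
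\begin{itemize}
\item The frame $g_0$ is a function of the $(X_s,y_s)$ with $|s|_\infty\le C_*\ell$. The links $h_{0,e_k}$ are computed from these $y_s$ alone.
\item For a deterministic \emph{slope} $\bb$, we have $g_i=\rho(\bb\cdot i)\,(g_0\circ\mathsf S_{\ell i})$ and $h_{i,i+e_k}=h_{0,e_k}\circ\mathsf S_{\ell i}$.
\end{itemize}
Its errors are $E_{ij}=g_ih_{ij}g_j^{-1}$. It has \emph{quality} $(\alpha,p)$ if $\PP(|E_{ij}-\mathrm{Id}|>\alpha)\le p$ for every edge.

A scheme $(g',h')$ of scale $M\ell$ is a \emph{coarsening with loss} $\gamma$ if there are $t_j\in\mathrm O(2)$, computed from the links $h$, and a deterministic $\cc$ with $|\cc|\le\gamma$, such that for every $I\in\Z^d$
\begin{equation}\label{eq:loss}
\avg_{j\in MI+[0,M)^d}\E\,|g'_It_j-\rho(\cc\cdot j)g_j|\le\gamma.
\end{equation}
\end{definition}

Frames and slopes are used only in the analysis. A coarsening need only be constructed at $I=0$: extending it by shifts, with slope $M(\bb+\cc)$, gives \eqref{eq:loss} for all $I$. Below, $M,T\ge2$ are powers of two.

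\begin{proposition}[Voting]\label{prop:vote}
Let a scheme have scale $\ell$ and quality $(\alpha,\alpha)$. If $M^d\alpha\le1$ and $M\ell\le2N$, it has a coarsening of scale $M\ell$, quality $(CM^{-1/4},Ce^{-\sqrt M/K})$ and loss $C(M^{-1/4}+e^{-\sqrt M/K})$. The cost is $O(M^{3d})$ per block.
\end{proposition}

\begin{proposition}[Averaging]\label{prop:avg}
Let a scheme have scale $\ell$ and quality $(\alpha,p)$ with $\alpha\le1/10$. If $T\ell\le2N$, it has a coarsening of scale $T\ell$ and loss $C(\alpha\sqrt{KG}+T^dp)$. For every $\alpha'>0$ this coarsening has quality
\[
\big(\alpha',\ CK(\alpha/\alpha')^2T^{2-d}+CT^dp\big).
\]
The cost is $O(T^d\log T)$ per block.
\end{proposition}

Voting makes gross errors exponentially rare, and averaging then reduces the small ones. The errors need not have mean zero. By stationarity their mean is the same on all parallel edges, so it only produces a linear phase, which translates the image.

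\section{Decoupling Inequalities}\label{sec:dec}

We use the following form of the Gaussian Brascamp--Lieb inequality.

\begin{lemma}[{\cite[Theorem 1]{CDP}}]\label{lem:cdp}
Let $(Y_i)$ be jointly Gaussian centered vectors whose covariance matrix is at most $K_1$ times its block diagonal part. Then $\E\prod_iF_i(Y_i)\le\prod_i(\E F_i(Y_i)^{K_1})^{1/K_1}$ for all measurable $F_i\ge0$.
\end{lemma}

Taking $F_i=e^{t\Psi_i/K_1}$ and expanding at $t=0$ gives
\begin{equation}\label{eq:var}
\Var\sum_i\Psi_i(Y_i)\le K_1\sum_i\Var\Psi_i(Y_i)
\end{equation}
for bounded $\Psi_i$, and hence for square integrable ones. The samples $f(w)$, $w\in(\Z/N\Z)^d$, have covariance between $\kappa^{-2}\mathrm{Id}$ and $\mathrm{Id}$. So \eqref{eq:var} holds with $K_1=\kappa^2$ for every partition of these samples, and likewise for the $X_w$. On the oversampled grid the covariance is nearly singular, and we need the next result.

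\begin{theorem}[Decoupling]\label{thm:dec}
Let $\ell$ be a power of two, and let $i$ range over a cube in $\Z^d$ of side at most $4N/\ell$. Let $\Psi_i$ be a bounded real function of the $(X_s,y_s)$ with $|s-\ell i|_\infty\le2C_*\ell$. Then
\[
\E\exp\Big(\frac1K\sum_i\Psi_i\Big)\le\prod_i(\E e^{\Psi_i})^{1/K},\qquad \Var\sum_i\Psi_i\le K\sum_i\Var\Psi_i .
\]
\end{theorem}

\begin{proof}
Let $R\le N$ be a power of two, put $T=N/R$, and partition $\mathcal G$ into the cubes $Ri+[0,R)^d$, $i\in(\Z/T\Z)^d$. We first check the hypothesis of Lemma~\ref{lem:cdp} for the restrictions of $X$ to these cubes. For $\phi:\mathcal G\to\C$ put $\hat\phi(k)=\sum_s\phi(s)e^{2\pi\ii k\cdot s/N}$. Then
\[
V(\phi):=\E\Big|\sum_s\phi(s)X_s\Big|^2=\|a\hat\phi\|_\Omega^2+\sigma^2\|\phi\|_2^2 .
\]
Let $\phi_i$ be the restriction of $\phi$ to the $i$th cube. Partition $\Omega$ into $R^d$ cubes $J$ of side $T$ with lowest corners $k_J$. The characters $\chi_i(k)=e^{2\pi\ii k\cdot i/T}$ are orthonormal for each $\|\cdot\|_J$. For $k=k_J+T\theta\in J$, Taylor expansion gives
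\[
\hat\phi_i(k)=\chi_i(k)\sum_{\nu\in\mathbb N_0^d}\frac{(2\pi\ii\theta)^\nu}{\nu!}c_{iJ\nu},\qquad
c_{iJ\nu}=\sum_{s\in[0,R)^d}\phi(Ri+s)\Big(\frac sR\Big)^\nu e^{2\pi\ii k_J\cdot s/N}.
\]
Parseval's identity on $(\Z/3R\Z)^d$ gives $\avg_J|c_{iJ\nu}|^2\le3^d\|\phi_i\|_2^2$. Let $P_i$ be the part of the series with $|\nu|\le p$. For $p=\lceil C\log(1/\sigma)\rceil$ we have $3^{d/2}\sum_{j>p}(2\pi d)^j/j!\le\sigma$. The triangle inequality in $\nu$ and the orthogonality of the $\chi_i$ then give
\begin{equation}\label{eq:taylor}
\|\hat\phi_i-\chi_iP_i\|_\Omega\le\sigma\|\phi_i\|_2,\qquad \Big\|\hat\phi-\sum_i\chi_iP_i\Big\|_\Omega\le\sigma\|\phi\|_2 .
\end{equation}

A polynomial $P$ of degree at most $p$ satisfies $\max_J|P|^2\le Cp^{2d}\|P\|_J^2$. It suffices to see this in one variable. It is trivial if $T\le Cp^2$. Otherwise Markov's derivative inequality shows that $|P|$ exceeds half its maximum on an interval of length $cT/p^2$. Thus an orthonormal basis $(q_l)$ of these polynomials satisfies $\sum_l|q_l|^2\le Cp^{2d}$ on $J$. Expanding each $P_i$ in this basis and using Cauchy--Schwarz in $l$ gives
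$\|\sum_i\chi_iP_i\|_J^2\le Cp^{2d}\sum_i\|P_i\|_J^2$.
With \eqref{eq:taylor} and $1/\kappa\le a_k\le1$, this yields $V(\phi)\le K_1\sum_iV(\phi_i)$ for $K_1=C\kappa^2p^{2d}$, as required.

Now let $R=C'\ell$, where $C'$ is a fixed power of two larger than $4C_*$. Split the given indices into a bounded number of classes so that, within a class, the $\Psi_i$ depend on distinct cubes of a translate of the partition. (If $R>N$, use singletons.) For one class, condition on $X$ and apply Lemma~\ref{lem:cdp} to $\E[e^{\Psi_i/K_1}\mid X]$, followed by Jensen's inequality. This proves the first inequality for that class with $K_1$ in place of $K$. H\"older's inequality combines the classes. The variance bound follows as in \eqref{eq:var}.
\end{proof}

\section{Small Ball Estimates and Local Irreducibility}\label{sec:irr}

Extend $f$ to $\C^d$ and put
\[
f^*(z)=\overline{f(\bar z)},\qquad F=ff^*,\qquad W(z)=e^{\pi\|\im z\|_1},\qquad \D_r=\{z:\max_j|z_j|<rL\}.
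\]
On $\R^d$, $F$ is the intensity. A \emph{lattice line} or \emph{lattice plane} is a complex coordinate line or two-plane through a point of $\Z^d\cap[0,3L)^d$. In a lattice plane we call the two free coordinates $z_1,z_2$. A \emph{central zero} is a zero of $f$ on a lattice line that lies in $\overline{\D}_4$.

We use thresholds $\tau\gg\tau_1\gg\tau_2$, which are fixed negative powers of $L$ chosen in this order. A bound $L^C$ never depends on a threshold that is still to be chosen.

\subsection{Small Ball Estimates}

\begin{lemma}\label{lem:small}
There is $\tau$ such that, for every sufficiently small $\tau_1$, the following hold with probability at least $1-C/L$. Parts (b)--(d) refer to points of $\D_{55}$.
\begin{itemize}
\item[(a)] $|f|\le LW$ on $\D_{60}$.
\item[(b)] On every lattice plane, $|f|+|\partial_1f|+|\partial_2f|\ge\tau W$.
\item[(c)] On every lattice line, $|f|+|f'|\ge\tau W$ and $|f|+|f^*|\ge\tau W$.
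\item[(d)] On every lattice plane, the set $\mathcal B=\{|f|+|f^*|\le\tau_1W\}$ is covered by at most $\tau_1^{-1/5}$ balls of radius $\tau_1$ centered in $\mathcal B$.
\item[(e)] Every lattice line contains at least $L$ zeros of $f$ in $\overline\D_2$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\E|f(z)|^2\le W(z)^2$. By subharmonicity, $\sup_{\D_{60}}|f/W|^{2d+1}\lesssim\int_{\D_{61}}|f/W|^{2d+1}$, and this integral has mean $O(L^{2d})$. This gives (a). By Cauchy's estimates, (a) bounds the first two derivatives of $f$ by $CLW$ on $\D_{59}$.

Fix $z\in\D_{61}$. Consider the frequencies $\omega=2\pi k/N$ in the cube of side $1/L$ at a corner of $(-\pi,\pi)^d$ where $|e^{\ii\omega\cdot z}|$ is largest. They form a fraction at least $cL^{-d}$ of all frequencies, and $|e^{\ii\omega\cdot z}|\ge cW(z)$ for each of them. Keeping only these terms shows that the covariance of $(f,\nabla f)/W$ is at least $L^{-C}\mathrm{Id}$. In particular, for every fixed $q$,
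\begin{equation}\label{eq:log}
\big\|\log|f(z)|-\log W(z)\big\|_{L_q}\le C_q\log L,\qquad \Var\log|f(z)|\le C .
\end{equation}
For the vector $(f(z),f(\bar z))$, pair each of these $\omega$ with $-\omega$ and use
\[
|c_1e^{t}+c_2e^{-t}|^2+|c_1e^{-t}+c_2e^{t}|^2=2|c_1+c_2|^2\cosh^2t+2|c_1-c_2|^2\sinh^2t
\]
with $t=\omega\cdot\im z$. After division by $W$, the covariance has eigenvalues at least $L^{-C}$ and $L^{-C}\delta^2$, where $\delta=\min(1,|\im z|)$. Hence, for $0\le\theta\le2$ and $0<t<1$,
\[
\PP(|f|+|f^*|\le tW)\le L^C\min(t^2,t^4/\delta^2)\le L^Ct^{2+\theta}\delta^{-\theta}.
\]
The factor $\delta^{-\theta}$ is locally integrable on a line for $\theta=1/2$, and on a plane for $\theta=19/10$.

Let $H$ be one of the four sums in (b)--(d), divided by $W$. On the event (a) it is $CL$-Lipschitz. So if $H\le t$ at $j$ points that are $t$-separated, then $\{H\le2t\}\cap\D_{56}$ has volume at least $j(ct/L)^2$ on a line, or $j(ct/L)^4$ on a plane. The expected volumes in the four cases are at most $L^C$ times $t^6$, $t^4$, $t^{5/2}$ and $t^{39/10}$. On (a), the largest possible $j$ therefore has mean at most $L^C$ times $t^2$, $t^2$, $t^{1/2}$ and $t^{-1/10}$. Markov's inequality and a union bound over the $O(L^d)$ lines and planes prove (b)--(d).

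Finally, the mean of $\log W$ on a circle of radius $r$ about $0$ in a lattice line is $2r$. By \eqref{eq:log} with large $q$, the means of $\log|f|$ on the circles of radii $2L$ and $L$ differ by at least $L$, except with probability $L^{-d-1}$. Jensen's formula gives (e).
\end{proof}

Put $r=\tau/L^2$. We will use the following consequence of (a), and its version with the coordinates exchanged.

\medskip\noindent\emph{Graph property.} Let $\zeta\in\D_{54}$ lie in a lattice plane, with $f(\zeta)=0$ and $|\partial_2f(\zeta)|\ge\tau W(\zeta)/3$. In the bidisc $|z_1-\zeta_1|<r^2$, $|z_2-\zeta_2|<r$, the zero set of $f$ is the graph of an $L^C$-Lipschitz holomorphic function of $z_1$.\medskip

This follows from Rouch\'e's theorem. On $|z_2-\zeta_2|=r$, the term $\partial_2f(\zeta)(z_2-\zeta_2)$ has modulus at least $\tau rW/3$, and the rest of $f$ is $O(Lr^2W)$.

\subsection{Local Irreducibility}

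The rest of this section is deterministic.

\begin{theorem}\label{thm:irr}
Assume (a)--(c) and (e) of Lemma~\ref{lem:small}. In each lattice plane, all central zeros lie in one connected component of $\mathcal Z=\{f=0\}\cap\D_{50}$.
\end{theorem}

\begin{proof}
By (b) and the graph property, $\mathcal Z$ is a smooth complex curve of area at most $L^C$. It carries the holomorphic form $dz_2/\partial_1f=-dz_1/\partial_2f$, whose norm is at most $C/(\tau W)$.

\emph{Step 1: a residue obstruction.} Let $(\zeta_0,t)$ be a central zero on a lattice line $z_2=t$. Let $\mathcal Y$ be its component, and put $\mathcal Y'=\mathcal Y\cap\{|z_2-t|\le L/2\}$. Let $q=\lceil C_1\log L\rceil$ with $C_1$ large. For numbers $\zeta_1,\dots,\zeta_q\ne\zeta_0$ of modulus at most $4L$, define
\[
\phi(z_1)=\frac{f(z_1,t)}{z_1-\zeta_0}\prod_{l=1}^q\frac{\zeta_0-\zeta_l}{z_1-\zeta_l}.
\]
We claim that the following two conditions cannot both hold:
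\begin{equation}\label{eq:obs}
(\zeta_l,t)\notin\mathcal Y\ \text{ for }1\le l\le q,\qquad\quad |\phi(z_1)|\le e^{\sqrt L+\pi|\im z_1|}\ \text{ on }\mathcal Y'.
\end{equation}
Suppose that they do. Put $j=L/4$ and $S(v)=\big(\frac{\sin(\pi v/j)}{\pi v/j}\big)^j$. Then $|S(v)|\le e^{\pi|\im v|}$ everywhere, and $|S(v)|\le\pi^{-j}e^{\pi|\im v|}$ for $|v|\ge L/4$. Consider the form
\[
\Theta=\phi(z_1)\,\frac{S(z_2-t)}{z_2-t}\,\frac{dz_2}{\partial_1f}
\]
on $\mathcal Y'$. By (c), $z_2$ is a local coordinate at every point of $\mathcal Y\cap\{z_2=t\}$. By \eqref{eq:obs}, $\phi$ has no pole on $\mathcal Y'$ and vanishes at all these points except $(\zeta_0,t)$. So $\Theta$ has exactly one pole on $\mathcal Y'$. Its residue is $\phi(\zeta_0)/\partial_1f(\zeta_0,t)=1$.

Take a smooth cutoff $\chi$ with $|d\chi|\le1$ that equals $1$ on $\{|z_1|\le20L,\ |z_2-t|\le L/4\}$ and is supported in $\{|z_1|<40L,\ |z_2-t|<L/2\}$. Its restriction to $\mathcal Y$ has compact support. Stokes' theorem gives
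\begin{equation}\label{eq:stokes}
\Big|\int_{\mathcal Y}d\chi\wedge\Theta\Big|=2\pi .
\end{equation}
Where $|z_2-t|\ge L/4$, we have $|\Theta|\le L^Ce^{\sqrt L}\pi^{-L/4}$. Where $|z_1|\ge20L$, the product in $\phi$ has modulus at most $2^{-q}$. Moreover $|f(z_1,t)/(z_2-t)|\le CLe^{\pi|\im z_1|}$ on $\mathcal Z$. This follows from (a) if $|z_2-t|\ge1$, and otherwise from $f(z_1,z_2)=0$ and the bound on $\partial_2f$. So $|\Theta|\le L^C2^{-q}$ there. The integral in \eqref{eq:stokes} is thus at most $L^C(2^{-q}+e^{\sqrt L}\pi^{-L/4})<1$. This contradiction proves the claim.

\emph{Step 2: one line.} Suppose that the central zeros on $z_2=t$ meet two components. One of them, $\mathcal Y$, contains at most half of these zeros. By (e), we can take distinct central zeros $(\zeta_l,t)\notin\mathcal Y$, $1\le l\le q$. Then $\phi$ is entire. Around any point there is a circle of radius at most $1$ that stays at distance $c/q$ from $\zeta_0,\dots,\zeta_q$. The maximum principle gives $|\phi|\le L^{Cq}e^{\pi|\im z_1|}$ on $\mathcal Y'$, so \eqref{eq:obs} holds. Hence the central zeros on any one lattice line lie in one component. The same is true for the lines $z_1=t'$.

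\emph{Step 3: two crossing lines.} Suppose that the component $\mathcal Y$ attached to $z_2=t$ contains no central zero on a lattice line $z_1=t'$. Then $|z_1-t'|\ge r^2$ on $\mathcal Y'$. Indeed, at a closer point $z$ we would have $|f(t',z_2)|\le CLr^2W$, and hence $|\partial_2f(z)|\ge\tau W/3$ by (c). The graph through $z$ would then meet the line $z_1=t'$ at a central zero. Taking $\zeta_1=\dots=\zeta_q=t'$ again gives $|\phi|\le L^{Cq}e^{\pi|\im z_1|}$ on $\mathcal Y'$, and so \eqref{eq:obs}. Thus any two crossing lattice lines have the same component, and the theorem follows.
\end{proof}

We observe $F$ rather than $f$, so the connecting paths must avoid the zeros of $f^*$.

\begin{lemma}\label{lem:gamma}
On the event of Lemma~\ref{lem:small}, all central zeros lie in a connected set $\Gamma\subset\D_{51}$, contained in the union of the lattice planes, on which $f=0$ and $|\nabla F|\ge\tau\tau_1W^2/2$.
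\end{lemma}

\begin{proof}
Join two central zeros of one plane by a path in $\mathcal Z$. Enlarge the balls of (d) to radius $\tau_1^{1/2}$. Each component of their union has diameter at most $2\tau_1^{3/10}$, and by (c) none contains a central zero. So the path contains a chain of points outside the enlarged balls that joins its endpoints in steps of length at most $\tau_1^{1/4}$.

Two consecutive points of the chain lie on one local graph. Project them, and the original balls, to its base disc. The projected balls have total diameter at most $2\tau_1^{4/5}$. Hence the segment between the two projected points avoids them after a perpendicular translation by at most $2\tau_1^{4/5}$. The two short segments that restore the endpoints lift to arcs of length at most $L^C\tau_1^{4/5}<\tau_1^{1/2}/2$, so these arcs also avoid $\mathcal B$. We obtain a path in $\{f=0\}\setminus\mathcal B$. On it $|\nabla F|=|f^*||\nabla f|\ge\tau\tau_1W^2/2$.

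Finally, any two lattice lines are linked by a sequence of lattice lines in which consecutive ones share a lattice plane. Each of these lines contains a central zero.
\end{proof}

\section{Local Decoding}\label{sec:local}

We prove Proposition~\ref{prop:local}. If a step of the algorithm cannot be carried out, it returns $\hat u\equiv1$.

\emph{Step 1: extending the intensity.} We use a self-truncating sampling kernel \cite{HT},
\[
\mathsf k(v)=\frac{\sin((2\pi+p/L)v)}{\pi v}\Big(\frac{\sin(v/L)}{v/L}\Big)^p,\qquad p=\lceil C_2\log L\rceil .
\]
Its Fourier transform equals $1$ on $[-2\pi,2\pi]$ and vanishes outside $(-4\pi,4\pi)$. Since $F$ has frequencies in $[-2\pi,2\pi]^d$, Poisson summation gives
\[
F(z)=3^{-d}\sum_{s\in\frac13\Z^d}F(s)\prod_j\mathsf k(z_j-s_j).
\]
Define $\tilde F$ by keeping only $|s|_\infty\le(C_*-1)L$ and replacing $F(s)$ by $y_s$. For $|\im v|\le53L$ we have $|\mathsf k(v)|\le e^{Cp+2\pi|\im v|}\min(1,L/|v|)^p$. Also $\E F(s)\le1$. If $C_*$ is large, the supremum over $\D_{53}$ of the omitted terms divided by $W^2$ therefore has mean $O(L^de^{-p})$. By \eqref{eq:noise}, the noise contributes $O(L^{d-A}e^{Cp})W^2$, except with probability $O(L^{d-A})$. Given $\tau_2$, we choose $C_2$ and then $A$ so that, with probability at least $1-C/L$,
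\begin{equation}\label{eq:ext}
|\tilde F-F|+|\nabla\tilde F-\nabla F|\le\tau_2W^2\quad\text{on }\D_{52}.
\end{equation}
The gradient bound comes from Cauchy's estimate. We work on this event and that of Lemma~\ref{lem:small}.

\emph{Step 2: separating the sheets.} Take the points of $\tau_2(\Z+\ii\Z)^d\cap\D_{52}$ that lie in lattice planes, where $1/\tau_2$ is an integer. Keep those with
\[
|\tilde F|\le\tau_2^{1/2}W^2,\qquad|\nabla\tilde F|\ge\tau\tau_1W^2/4 .
\]
Join two kept points if their distance is at most $\tau_2^{1/4}$. Choose a kept point on the first coordinate axis in $\D_3$, and compute its cluster. Such a point exists by Lemma~\ref{lem:small}(c) and (e).

Since $|\nabla F|\le CLW(|f|+|f^*|)$, at a kept point one of $|f|/W$ and $|f^*|/W$ is at least $c\tau\tau_1/L$, and the other is at most $\tau_2^{1/3}$. Joined points have the same small factor. Suppose that it is $f$ on the chosen cluster; the other case is the complex conjugate of this one.

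By Lemma~\ref{lem:small}(c) and Rouch\'e's theorem, each point of the cluster on a lattice line is within $\tau_2^{1/4}/3$ of a zero of $f$ on that line. These zeros are $L^{-C}$-separated. They are also at distance at least $L^{-C}$ from the real axis, where $|f|=|f^*|\ge\tau/2$. All grid points within $2\tau_2$ of $\Gamma$ are kept, so by Lemma~\ref{lem:gamma} they belong to the cluster. Select a maximal $\tau_2^{1/4}$-separated subset of the cluster on each lattice line. It lists every central zero exactly once, to accuracy $\tau_2^{1/4}$. Its other points approximate noncentral zeros.

\emph{Step 3: phase increments.} Let $\psi_0(\zeta)=\operatorname{Arg}(1-1/\zeta)$ for $\zeta\notin[0,1]$. Put $\psi(\zeta)=\chi_0(\zeta/L)\psi_0(\zeta)$, where $\chi_0$ is a fixed smooth radial cutoff, equal to $1$ on the disc of radius $1/2$ and supported in the unit disc. The function $\psi-\psi_0$ extends smoothly to $\C$. Its Laplacian $\mu$ is supported in $|\zeta|\le L$, is odd under conjugation, and is $O(L^{-3})$.

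For an edge $e=(v,v+e_k)$ in $[0,3L)^d$, put $f_e(\zeta)=f(v+\zeta e_k)$. Let $\Delta_e$ be the continuous change of $\arg f$ along $e$. Then
\begin{equation}\label{eq:incr}
\sum_{f_e(\zeta)=0}\psi(\zeta)=\Delta_e+\eta_e,\qquad \eta_e=\frac1{2\pi}\int_\C\mu\log|f_e|\,dA .
\end{equation}
To prove this, first let $f_e(\zeta)=\zeta-\zeta_0$. Then $\Delta_e=\psi_0(\zeta_0)$. Also $\eta_e=\psi(\zeta_0)-\psi_0(\zeta_0)$, because as functions of $\zeta_0$ both sides have Laplacian $\mu$ and vanish at infinity. The identity extends to polynomials by additivity, and to entire functions without zeros on $[0,1]$ by Taylor approximation.

By stationarity, $\E\eta_e$ depends only on $k$. We take it as the $k$th coordinate of $\bb_0$. Since $\mu$ is odd and $\log W$ is even, \eqref{eq:log} gives
\[
|\bb_0|\lesssim\log L/L,\qquad\Var\eta_e\lesssim L^{-2},\qquad \PP\big(\max_e|\eta_e|>1/10\big)\lesssim1/L .
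\]
We exclude the last event too. Only central zeros contribute to \eqref{eq:incr}. Summing $\psi$ over the list from Step 2 therefore yields an edge function
\[
\varphi_e=\varsigma(\Delta_e+\eta'_e),\qquad|\eta'_e-\eta_e|\le L^{-2},
\]
with one unknown sign $\varsigma$. The curl of $\Delta$ takes values in $2\pi\Z$. So reducing the curl of $\varphi$ modulo $2\pi$ gives the curl of $\varsigma\eta'$, and hence its sums along closed paths.

\emph{Step 4: averaging over parallel lines.} For $w\in Q$ and $v\in\Z^d\cap[0,\sqrt L)^d$, let $\pth_{vw}$ be the concatenation of $\pth(0,v)$, $\pth(v,v+w)$ and $\pth(v+w,w)$. We compute
\[
\hat\theta(w)=\varphi(\pth(0,w))+\avg_v\ \varsigma\big[\eta'(\pth_{vw})-\eta'(\pth(0,w))\big]
\]
and return $\hat u=e^{\ii\hat\theta}$. Modulo $2\pi$,
\[
\varsigma\hat\theta(w)=\arg f(w)-\arg f(0)+\avg_v\eta(\pth_{vw})+O(1/L).
\]
The average has mean $\bb_0\cdot w$. The two short parts of the paths contribute standard deviation $O(L^{-1/2})$. The middle part has $d$ straight legs, and the sum of $\eta$ along one leg has variance $O(1)$. As $v$ varies, each leg is spread evenly over at least $\sqrt L$ parallel lines. The restriction of $f$ to a lattice line is determined by its $N$ integer samples. So \eqref{eq:var} bounds the variance of each averaged leg by $C\kappa^2L^{-1/2}$.

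The excluded events have probability $O(1/L)$, and $\E\big|X_w/|X_w|-f(w)/|f(w)|\big|^2\lesssim\kappa\sigma$. Altogether $\E\min_g\|g\hat u-u\|_Q\le C\kappa L^{-1/4}\le L^{-1/5}$. Every step takes time $L^C$. \qed

\section{Proofs of Main Results}\label{sec:proofs}

For a scheme, let $h(i\to j)$ be the ordered product of the links along $\pth(i,j)$. Then $g_i\,h(i\to j)\,g_j^{-1}$ is the product of the errors along this path. Call an edge \emph{bad} if $|E_{ij}-\mathrm{Id}|>\alpha$.

\subsection{Proof of Proposition~\ref{prop:vote}}

Let $P=[0,2M)^d\cap\Z^d$. On maps $P\to\mathrm O(2)$ we use the pseudometric $D(t,t')=\min_{g\in\mathrm O(2)}\|gt-t'\|_P$, which can be computed in time $O(|P|)$. For each $i\in P$ put $t^{(i)}_j=h(i\to j)$. Let $t$ be the one among the $t^{(i)}$ with least average distance to all of them. Let $g'_0$ minimize $\|g'_0t-g\|_P$, where $g=(g_j)_{j\in P}$, and take $\cc=0$.

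Let $B$ be the number of nodes of $P$ with a bad edge in a positive direction. Theorem~\ref{thm:dec} and $M^d\alpha\le1$ give $\E e^{B/K}\le C$. So $B\le\sqrt M$ except with probability $Ce^{-\sqrt M/K}$. A given edge lies on $\pth(i,j)$ for at most a fraction $(2M)^{1-d}\le1/M$ of the pairs $(i,j)$. If $\pth(i,j)$ has no bad edge, then $|g_it_j^{(i)}-g_j|\le2dM\alpha$. When $B\le\sqrt M$, the triangle inequality and the choice of $t$ therefore give
\[
D(t,g)\le3\avg_iD(t^{(i)},g)\lesssim M\alpha+\sqrt{B/M}\lesssim M^{-1/4}.
\]
This bounds the loss.

For $I=e_k$, let $\tilde t$ be the map obtained in the same way on $\tilde P=MI+P$. Define $h'_{0I}$ as a minimizer of $\|t-h\tilde t\|_{P\cap\tilde P}$. The overlap is half of each cube. So if the bound above holds in both cubes, the candidate $(g'_0)^{-1}g'_I$ has residual $O(M^{-1/4})$, and the minimizer is within $O(M^{-1/4})$ of this candidate. This gives the quality. \qed

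\subsection{Proof of Proposition~\ref{prop:avg}}

If an edge is not bad, then $E_{ij}=\rho(\epsilon_{ij})$ with $|\epsilon_{ij}|\le\alpha$. Put $\epsilon_{ij}=0$ on bad edges. The edge function $\epsilon$ is stationary, since rotations commute. Let $\cc=(\E\epsilon_{0,e_k})_k$, which we also regard as a constant edge function.

Let $P=[0,2T)^d\cap\Z^d$, with discrete gradient $\nabla$ and Laplacian $\mathcal L=\nabla^*\nabla$. Decompose
\[
\epsilon=\cc+\nabla\vartheta+\omega,\qquad\vartheta=\mathcal L^+\nabla^*(\epsilon-\cc).
\]
Since $\cc$ is a gradient on $P$, $\omega$ is the projection of $\epsilon$ on the orthogonal complement of the gradients. Thus $\omega$ is determined by the curl of $\epsilon$. Theorem~\ref{thm:dec} gives
\begin{equation}\label{eq:green}
\E\langle v,\vartheta\rangle^2\lesssim K\alpha^2\langle v,\mathcal L^+v\rangle\qquad(v\in\R^P).
\end{equation}
The eigenvalues of $\mathcal L$ are $\sum_k4\sin^2(\pi\nu_k/4T)$ for $\nu\in P$. Hence $\operatorname{tr}\mathcal L^+\lesssim G|P|$ and $\|\mathcal L^+\|_{op}\lesssim T^2$.

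Suppose that $P$ has no bad edge, and let $\varsigma=\det g_0$. The product of the links around a unit square based at $i$ is a rotation. Its angle is $\det g_i$ times the curl of $\epsilon$ on that square, and $\det g_i=\varsigma\det h(0\to i)$. So the links determine the curl of $\varsigma\epsilon$. From it we compute $\varsigma\omega$ by a fast cosine transform. Set
\[
t_j=\rho\big(-\varsigma\omega(\pth(0,j))\big)\,h(0\to j),\qquad g'_0=\rho(\vartheta_0)g_0 .
\]
Since $g_0h(0\to j)=\rho(\epsilon(\pth(0,j)))g_j$, we get
\begin{equation}\label{eq:exact}
g'_0t_j=\rho(\cc\cdot j+\vartheta_j)g_j .
\end{equation}
By \eqref{eq:green}, $\E\|\vartheta\|_P^2\lesssim K\alpha^2G$. A bad edge occurs with probability $O(T^dp)$, and the output in that case is irrelevant. This bounds the loss.

For $I=e_k$, let $\tilde t,\tilde\vartheta,\tilde\omega$ be the corresponding objects on $\tilde P=TI+P$, and suppose that $\tilde P$ has no bad edge either. On $P\cap\tilde P$ put $\delta=\vartheta-\tilde\vartheta$, and let $\bar\delta$ be its average. By \eqref{eq:exact},
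\[
t_j\tilde t_j^{-1}=(g'_0)^{-1}\rho(\delta_j)g'_I .
\]
The determinant of this matrix gives the relative sign of the two cubes. So we know $\varsigma\nabla\delta=\varsigma(\tilde\omega-\omega)$, and hence $\varsigma(\bar\delta-\delta_j)$. Fix $j$ in the overlap and define $h'_{0I}=\rho(\varsigma(\bar\delta-\delta_j))\,t_j\tilde t_j^{-1}$. Its error is exactly $\rho(\bar\delta)$. Apply \eqref{eq:green} in both cubes, with $v$ the uniform probability vector on the overlap. This gives $\E\bar\delta^2\lesssim K\alpha^2T^{2-d}$, and Chebyshev's inequality gives the quality. \qed

\subsection{Proofs of Theorem~\ref{thm:poisson} and Theorem~\ref{thm:heavy}}

Let $L$ be the least power of two above $\Lambda^{C_3}$, with $C_3=C_3(d)$ large. If the exponent $C$ in the theorems is large enough, we may pass to the reduced model. For any prescribed $c_0(d)>0$, a large $C_3$ also ensures $KG\le L^{c_0}$.

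\emph{Step 1: the first scheme.} Apply Proposition~\ref{prop:local} to the shifted data to obtain $\hat u_i$ on $Q_i=Li+Q$. Let $g_0$ minimize $\|g\hat u_0-u\|_{Q_0}$. Let $h_{0,e_k}$ minimize $\|\hat u_0-h\hat u_{e_k}\|_{Q'}$, where $Q'=Q_0\cap Q_{e_k}$. With slope $L\bb_0$, this defines a scheme of scale $L$.

We have $\E u(w)^2=0$. By \eqref{eq:var}, $|\avg_{Q'}u^2|\le1/2$ except with probability $O(\kappa^2L^{-d})$. In that case the second moment matrix of $u$ on $Q'$ is at least $\mathrm{Id}/4$, so $\|Bu\|_{Q'}\ge|B|/2$ for every real $2\times2$ matrix $B$. Comparing $h_{0,e_k}$ with $g_0^{-1}g_{e_k}$ then gives
\[
|E_{0,e_k}-\mathrm{Id}|\lesssim\|g_0\hat u_0-u\|_{Q_0}+\|g_{e_k}\hat u_{e_k}-u\|_{Q_{e_k}} .
\]
By Markov's inequality, the scheme has quality $(L^{-1/11},L^{-1/11})$.

\emph{Step 2: reaching scale $2N$.} Suppose we have a scheme of quality $(\alpha,\alpha)$ and scale $\ell$, with $\alpha\le L^{-1/11}$ and $1/\alpha\le\ell<2N$. Choose powers of two $M\asymp\alpha^{-1/(2d)}$ and $T_0\asymp\alpha^{-7}$. We may assume $KG\le M^{1/4}$.

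If $M\ell\ge2N$, apply Proposition~\ref{prop:avg} with $T=2N/\ell$. The loss is $O(\sqrt\alpha)$. Otherwise apply Proposition~\ref{prop:vote}, and then Proposition~\ref{prop:avg} with
\[
T=\frac{2N}{M\ell}\quad(d=2),\qquad T=\min\Big\{\frac{2N}{M\ell},T_0\Big\}\quad(d\ge3).
\]
In both cases $T^de^{-\sqrt M/K}\le T^de^{-GM^{1/4}}\le\alpha^3$, so both losses are $O(M^{-1/8})$. If the new scale is less than $2N$, then $d\ge3$ and $T=T_0$. The new scheme then has quality $(\alpha^2,\alpha^2)$, and we repeat.

The process ends at scale $2N$. Since $\alpha$ is squared in each round, the losses sum to $O(L^{-c})$. Only the blocks in a cube of side $O(N)$ are needed. Since $M^2\le\ell$ and the scales grow geometrically, the total cost is $O(nL^C+n\log n)$.

\emph{Step 3: the phases.} For $w\in[0,2N)^d$, let $j_k=\lfloor w/\ell_k\rfloor$ be its node in the $k$th scheme, whose scale is $\ell_k$. Define $\hat U(w)$ by applying to $\hat u_{j_0}(w)$ the matrices $t_{j_0},t_{j_1},\dots$ of the successive coarsenings. Let $\cc_k$ be their deterministic vectors and $g$ the final frame at the origin. Put $\bar\bb=\bb_0+\sum_k\cc_k/\ell_k$, so that $|\bar\bb|\lesssim\log L/L$. We have $\cc_k\cdot j_k=\cc_k\cdot w/\ell_k+O(|\cc_k|)$. Summing \eqref{eq:loss} over the scales therefore gives
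\[
\E\avg_{w\in[0,2N)^d}\big|g\hat U(w)-e^{\ii\bar\bb\cdot w}X_w/|X_w|\big|\lesssim L^{-c}.
\]
To make the linear phase periodic, compute
\[
\theta_k=\operatorname{Arg}\avg_{w\in[0,N)^d}\hat U(w+Ne_k)\overline{\hat U(w)},\qquad U_\star(w)=e^{-\ii\theta\cdot w/N}\hat U(w).
\]
Since $X$ is $N$-periodic, $\theta_k$ equals $(\det g)N\bar b_k$ modulo $2\pi$, up to an error of mean size $O(L^{-c})$. Hence $gU_\star$ is within $O(L^{-c})$ in mean of $e^{2\pi\ii\nu\cdot w/N}X_w/|X_w|$ on $[0,N)^d$. Here $\nu\in\Z^d$ and $|\nu|\lesssim N\log L/L$.

\emph{Step 4: the image.} Let $\bar y_w$ be $y_w$ clipped to $[0,L]$. By \eqref{eq:noise},
\[
\E\big(\sqrt{\bar y_w}-|f(w)|\big)^2\le\E\big|\bar y_w-|f(w)|^2\big|\lesssim1/L .
\]
The map $\x\mapsto(f(w))_{w\in[0,N)^d}$ is unitary. Let $\z_\star$ be the preimage of $(\sqrt{\bar y_w}\,U_\star(w))_w$, computed by one fast Fourier transform. By Step 3 and Cauchy--Schwarz, $\z_\star$ is within $O(L^{-c}\sqrt n)$ in mean of a cyclic translate of $\x$ by $\nu$, up to a phase and a cyclic conjugate reflection. The cyclic and ordinary operations differ only on the pixels within $|\nu|+1$ of the boundary. These have expected energy $O(n\log L/L)$. Therefore
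\[
\E\,\dist(\z_\star,\x)\lesssim L^{-c}\sqrt n .
\]
Finally, $\|\x\|_2^2\ge n/(2\kappa^2)$ except with probability $e^{-cn}$. For large $C_3$, Markov's inequality proves both theorems. \qed

\section{Lower Bounds}\label{sec:lower}

\subsection{Proof of Theorem~\ref{thm:lower}}

Let $\x'=\x+\lambda^{-1/2}\x''$, where $\x''$ is an independent copy of $\x$. Then the mutual information satisfies $I(\x;y)\le n\log(1+\lambda)+I(\x;y\mid\x')$. The last term is at most the expected Kullback--Leibler divergence from the law of $y$ given $\x$ to independent Poisson laws with means $\lambda|f_{\x'}(s)|^2+1$. The divergence between Poisson laws with means $\mu$ and $\mu'$ is at most $(\mu-\mu')^2/\mu'$. Here this is $O(1+|f_{\x''}(s)|^4)$ for each $s$. Thus $I(\x;y)\le n\log(1+\lambda)+Cn$.

Let $D=\E\,\dist^2(\z,\x)$. Apply the optimal symmetry to $\z$, with its phase rounded to a multiple of $2\pi2^{-n}$, and restrict the result to $\Omega$. This gives an approximation of $\x$ with mean squared error $D'\le2D+Cn4^{-n}$. It is a function of $y$ and of a variable with at most $e^{Cn}$ values. The Gaussian maximum entropy bound gives
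\[
n\log(\pi e)-I(\x;y)\le Cn+n\log(\pi eD'/n).
\]
So $D'\ge cn/(1+\lambda)$. The claim follows because $\lambda\le n$. \qed

\subsection{Proof of Theorem~\ref{thm:adv}}

The construction uses slowly varying phases, a source of instability studied in \cite{BEGM}. Write $e^{\ii\cos\theta}=\sum_jq_je^{\ii j\theta}$. The coefficients $q_j=\ii^jJ_j(1)$ decay exponentially, and $\max_j|q_j|<0.77$. Let $U$ be cyclic convolution with $(q_j)$ in the first coordinate. It is unitary, since its multiplier is unimodular.

Ordinary convolution would multiply $f(s)$ by $e^{\ii\cos(2\pi s_1/N)}$. The two convolutions differ only through the terms that wrap around the box. By independence of the pixels,
\[
\E\big|f_{\x'}(s)-e^{\ii\cos(2\pi s_1/N)}f(s)\big|^2\lesssim\frac1N\sum_{t\ge1}\Big(\sum_{|j|\ge t}|q_j|\Big)^2\lesssim\frac1N .
\]
This proves the first claim.

The inner product of $\x'$ with a translate of $\x$, or of its conjugate reflection, is a Gaussian quadratic form of bounded operator norm. Its mean has modulus at most $0.78n$, and only $O(n)$ of these forms are nonzero. By Bernstein's inequality, with probability at least $1-e^{-cn}$ all of them have modulus at most $0.8\|\x\|_2^2$. Then $\dist^2(\x',\x)\ge0.4\|\x\|_2^2$. \qed

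\section{Discussion}

For speckle images, one unmasked pattern needs the same order of photons as independent random measurements, up to logarithmic factors when $d=2$. It can also be decoded in near-linear time.

Several questions remain. Our exponent $C$ is large, and the estimator is not meant for practical use. The dose is polynomial in $1/\beta$, while Theorem~\ref{thm:lower} requires only order $\beta^{-2}$. We do not know whether a bounded dose suffices for $d=2$. Finally, the proof uses Gaussian pixels that fill a box. Real-valued images and curved supports need further work.

\begin{thebibliography}{99}\small
\bibitem{AMMSS} E. Abbe, L. Massouli\'e, A. Montanari, A. Sly and N. Srivastava. Group synchronization on grids. \emph{Math. Stat. Learn.} 1, 2018.
\bibitem{BEGM} A. Barnett, C. L. Epstein, L. Greengard and J. Magland. Geometry of the phase retrieval problem. \emph{Inverse Problems} 36, 2020.
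\bibitem{BBE} T. Bendory, R. Beinert and Y. C. Eldar. Fourier phase retrieval: uniqueness and algorithms. arXiv:1705.09590.
\bibitem{BS} Yu. M. Bruck and L. G. Sodin. On the ambiguity of the image reconstruction problem. \emph{Opt. Commun.} 30, 1979.
\bibitem{CJWX} J.-F. Cai, Z. Jin, T. Wu and R. Xia. Stable recovery and benign overparameterized landscapes for phase retrieval from coded diffraction patterns. arXiv:2609.30825.
\bibitem{CLS} E. J. Cand\`es, X. Li and M. Soltanolkotabi. Phase retrieval from coded diffraction patterns. \emph{Appl. Comput. Harmon. Anal.} 39, 2015.
\bibitem{CF} P. Chen and A. Fannjiang. Fourier phase retrieval with a single mask by Douglas--Rachford algorithms. \emph{Appl. Comput. Harmon. Anal.} 44, 2018.
\bibitem{CDP} W.-K. Chen, N. Dafnis and G. Paouris. Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. \emph{Adv. Math.} 280, 2015.
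\bibitem{EE} V. Elser and S. Eisebitt. Uniqueness transition in noisy phase retrieval. \emph{New J. Phys.} 13, 2011.
\bibitem{Fienup} J. R. Fienup. Phase retrieval algorithms: a comparison. \emph{Appl. Opt.} 21, 1982.
\bibitem{Fried} D. L. Fried. Least-square fitting a wave-front distortion estimate to an array of phase-difference measurements. \emph{J. Opt. Soc. Am.} 67, 1977.
\bibitem{Goodman} J. W. Goodman. \emph{Speckle Phenomena in Optics}. Roberts and Company, 2007.
\bibitem{GH} P. Griffiths and J. Harris. \emph{Principles of Algebraic Geometry}. Wiley, 1978.
\bibitem{Hayes} M. H. Hayes. The reconstruction of a multidimensional sequence from the phase or magnitude of its Fourier transform. \emph{IEEE Trans. Acoust. Speech Signal Process.} 30, 1982.
\bibitem{HT} H. D. Helms and J. B. Thomas. Truncation error of sampling-theorem expansions. \emph{Proc. IRE} 50, 1962.
\bibitem{HL} G. Huang and S. Li. PhaseLift for coded diffraction patterns: optimal sampling rate. arXiv:2608.02450.
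\bibitem{HLN} G. Huang, S. Li and D. Needell. Stable phase retrieval: optimal rates in Poisson and heavy-tailed models. arXiv:2510.00551.
\bibitem{IL} D. Izraelevitz and J. S. Lim. A new direct algorithm for image reconstruction from Fourier transform magnitude. \emph{IEEE Trans. Acoust. Speech Signal Process.} 35, 1987.
\bibitem{LFB} R. G. Lane, W. R. Fright and R. H. T. Bates. Direct phase retrieval. \emph{IEEE Trans. Acoust. Speech Signal Process.} 35, 1987.
\end{thebibliography}
\end{document}
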